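\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{known}[theorem]{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Mf}{\mathcal M_f}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Unique ergodicity of hedgehogs with critical points}
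\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
P\'erez-Marco proved that a non-linearizable hedgehog is uniquely ergodic
when the map is univalent around it. We prove unique ergodicity on the
boundary of a hedgehog, linearizable or not, that may contain any number of
critical points, provided that the critical values are accessible at a
H\"older rate. By the bounds of Dudko and Lyubich, the quadratic Mother
Hedgehogs have this property. Hence the postcritical set of
$e^{2\pi i\theta}z+z^2$ is uniquely ergodic for every irrational $\theta$,
which removes the high type condition from a theorem of Avila and Cheraghi.
The proof uses quasi-invariant curves pinched along the critical orbits.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K\subset\C$ be a compact connected set that contains $0$, is not a
point, and is \emph{full}, that is, has connected complement. Let $f$ be
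holomorphic on a connected open neighborhood $U$ of $K$, with
\[
 f(0)=0,\qquad f'(0)=e^{2\pi i\theta},\quad\theta\in\R\setminus\mathbb Q,
 \qquad f(K)=K.
\]
Suppose that $f$ is one-to-one on a closed Jordan disk $D$ with
$K\subset D\subset U$. We allow $K$ to meet $\partial D$, so $K$ may contain
critical points of $f$. Any extension of $f|_D$ to a homeomorphism of $\C$
induces a homeomorphism of the circle of prime ends of $K$. The latter does
not depend on the extension, since two extensions are isotopic relative to
$D$. As in \cite{PM26}, it is part of the setting that this circle map has
irrational rotation number. We then call $K$ a \emph{Siegel compactum}, or
a \emph{hedgehog}.

Let $G$ be the Green function of $\C\setminus K$ with pole at infinity, and
let $\Mf(K)$ be the set of invariant Borel probability measures on $K$.

\begin{definition}\label{def:nonflat}
The Siegel compactum $K$ is \emph{non-flat} if, for every critical point
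$c\in K$, the value $v=f(c)$ is the landing point of an arc
$R_v\subset\C\setminus f(D)$ such that, for some $C,a>0$,
\begin{equation}\label{eq:nonflat}
 |z-v|\le C\,G(z)^a\qquad(z\in R_v).
\end{equation}
\end{definition}

The condition is empty when $K$ contains no critical point. It also holds
when $f(D)$ is a quasidisk. Indeed, the exterior Riemann map of $f(D)$ is
then H\"older continuous and the Green function of $\C\setminus f(D)$ is at
most $G$, so one may take for $R_v$ an external ray of $f(D)$.

\begin{theorem}[Unique ergodicity with critical points]\label{thm:main}
Let $K$ be a non-flat Siegel compactum. Then $f|_{\partial K}$ has exactly
one invariant probability measure $\omega$. More precisely:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $0\in\partial K$, in particular if $f$ is not linearizable at $0$,
then $\Mf(K)=\{\delta_0\}$.
\item If $0$ lies in a component $\Delta$ of $\Int K$, then $f|_\Delta$ is
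conformally conjugate to a rotation, and $\omega$ is the harmonic measure of
$\Delta$ at $0$. The other ergodic measures on $K$ are $\delta_0$ and the
angular measures on the invariant circles of $\Delta$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:birkhoff}
For every $\varphi\in C(\partial K)$, the averages
$\frac1N\sum_{j=0}^{N-1}\varphi\circ f^j$ converge to $\int\varphi\,d\omega$
uniformly on $\partial K$.
\end{corollary}

The main application concerns $f_\theta(z)=e^{2\pi i\theta}z+z^2$. Its
\emph{postcritical set} is the closure of the orbit of the critical value.

\begin{theorem}[Quadratic polynomials]\label{thm:quadratic}
For every irrational $\theta$, the polynomial $f_\theta$ is uniquely ergodic
on its postcritical set. The invariant measure $\omega_\theta$ is $\delta_0$
if $0$ is a Cremer point, and otherwise is the harmonic measure of the Siegel
disk at $0$.
\end{theorem}

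\begin{corollary}\label{cor:physical}
For every irrational $\theta$ and Lebesgue almost every $z$ in the Julia set
of $f_\theta$, the measures $\frac1N\sum_{j=0}^{N-1}\delta_{f_\theta^j(z)}$
converge weakly to $\omega_\theta$.
\end{corollary}

These Julia sets can have positive area \cite{BC}.

\bigskip
\textbf{Background on the problem.}
\medskip

Hedgehogs and their external circle maps were introduced by P\'erez-Marco
\cite{PM97}. He recently proved his conjecture on their unique ergodicity
\cite{PM26}. His theorem is the case of Theorem~\ref{thm:main} in which $f$
is non-linearizable and univalent near $K$. In that univalent setting,
\cite{PM26} also announces, without proof, the unique ergodicity of the
boundary of the Siegel disk of a linearizable hedgehog.

\medskip

Univalence near $K$ excludes the hedgehog that governs the global dynamics of
a polynomial, namely the Mother Hedgehog \cite{Chi,DL}, which reaches a
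critical point. Dudko and Lyubich \cite{DL} constructed it for every
$f_\theta$. Its boundary is the postcritical set; see
\cite[Section 2]{Lim}, where this set is shown to have zero area.
Theorem~\ref{thm:quadratic} and Corollary~\ref{cor:physical} were proved by
Avila and Cheraghi \cite{AC} for $\theta$ of high type, by near-parabolic
renormalization. They are also clear when the Siegel disk is a Jordan domain
with the critical point on its boundary, which is the case for almost every
$\theta$ \cite{PZ}. To our knowledge they were open for general $\theta$, in
particular for Cremer parameters whose continued fraction entries do not
eventually become large.

\medskip

We keep the plan of \cite{PM26}: polynomial Birkhoff averages are nearly
constant on a curve around $K$, and the maximum principle carries this to
$K$. The curves used there come from the hyperbolic Denjoy--Yoccoz lemma,
which needs an analytic circle diffeomorphism. A critical point makes the
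circle map singular, and every curve close to $K$ and surrounding it has
points that fall into $K$. We therefore iterate backwards, and use a chain
of arcs that touches $K$ along the critical orbits. These arcs have infinite
hyperbolic length. For an orbit segment of length $Q$, we show that only a
part of length $O(Q)$ matters. A length--area estimate then bounds the sum of
the diameters of its pullbacks by $o(Q)$.

Two further tools are borrowed. The Schwarz lemma for lenses is Sullivan's
device for the Epstein class \cite{dMvS}, in the approximate form of de Faria
and de Melo \cite{dFdM}. The control of exponentially small disks adapts
estimates of Przytycki \cite{Prz} and Denker--Przytycki--Urba\'nski
\cite{DPU}. We prove the versions that we need. Theorem~\ref{thm:main} uses
no renormalization and no a priori bounds. Those of \cite{DL} enter only in
Section~\ref{sec:quadratic}. We do not know whether non-flatness can be
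dropped; see Section~\ref{sec:further}.

\section{Holomorphic Birkhoff sums}

Let $T=(f|_K)^{-1}$. It has the same invariant measures as $f|_K$. Put
\[
 A_N\varphi=\frac1N\sum_{j=0}^{N-1}\varphi\circ T^j .
\]
The following variant of the criterion of \cite{PM26} allows the boundary to
touch $K$.

\begin{proposition}[Pinched boundary criterion]\label{prop:criterion}
Let $P$ be a polynomial, $E\subset K$ a finite set, and $\Omega$ a bounded
open set containing $K\setminus E$. Suppose that $A_NP$ extends from
$K\setminus E$ to a bounded holomorphic function on $\Omega$ and that, for
some $b\in\C$, $\limsup|A_NP-b|\le\varepsilon$ at each point of
$\partial\Omega\setminus E$. Then $\norm{A_NP-P(0)}_K\le2\varepsilon$.
\end{proposition}

\begin{proof}
For bounded functions the maximum principle tolerates finitely many
exceptional boundary points. So $|A_NP-b|\le\varepsilon$ on $K\setminus E$,
and on $K$ by continuity. Finally, $A_NP(0)=P(0)$.
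\end{proof}

Until Section~\ref{sec:quadratic}, $K$ is a non-flat Siegel compactum. The
letters $C$ and $a$ denote positive constants that may change from line to
line. They never depend on the level $n$ introduced in
Section~\ref{sec:return}. We write $d$ for the product of the local degrees
of the critical points in $K$, and $\Lambda\ge2$ for a bound on $|f'|$ and
$|f''|$ near $K$.

\section{External coordinates}\label{sec:external}

Let $h:\C\setminus\overline\D\to\C\setminus K$ be an exterior Riemann map,
and put $\Psi(w)=h(e^{-2\pi iw})$ for $w$ in the upper half-plane $\HH$. Thus
$G(\Psi(w))=2\pi\im w$. For $x\in\R$, we denote by $\Psi(x)$ the angular
limit, when it exists. We use the following classical facts \cite{GM,Pom}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E:area} As $t\downarrow0$, the collar $\Psi(\{0<\im w\le t\})$
enters every neighborhood of $K$, and its area $\mathcal E(t)$ tends to $0$.
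\item\label{E:koebe} $\im w\le C\dist(\Psi(w),K)^{1/2}$ for $\im w\le1$.
\item\label{E:beurling} The set of $x\in\R/\Z$ for which $\Psi(x)$ lies in a
disk of radius $r$ centered on $\partial K$ has positive measure, at most
$Cr^{1/2}$ (Beurling).
\item\label{E:lindelof} A curve in $\C\setminus K$ landing at $z\in K$ lifts
to a curve landing at some $x\in\R$, and $\Psi(x)=z$ (Lindel\"of).
\end{enumerate}

The map $f$ is injective on $D$ and locally injective at its non-critical
points. Thickening $D$ slightly away from the critical points, we obtain a
closed Jordan disk $D'\supset D$ on which $f$ is injective and whose interior
contains every non-critical point of $D$. Extend $f|_{D'}$ to a homeomorphism
$\tilde f$ of $\C$. It lifts under $\Psi$ to a homeomorphism $\tilde g$ of
$\HH$, which extends to $\HH\cup\R$ by Carath\'eodory's theory. Put
\[
 g=\tilde g|_\R,\qquad \gamma=g^{-1}.
\]
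These are increasing homeomorphisms commuting with $x\mapsto x+1$. By
\ref{E:lindelof}, $\Psi(g(x))=f(\Psi(x))$ whenever either side is defined.

Let $X\subset\R$ be the set of landing points of the lifts of the arcs $R_v$.
If $K$ contains no critical point, choose instead $\xi$ with
$\int_0^1|\Psi'(\xi+iy)|^2dy<\infty$, as \ref{E:area} allows, and put
$X=\xi+\Z$. Write $k=\#(X/\Z)\ge1$. In both cases each $\xi\in X$ is the end
of an arc in $\HH$ on which
\begin{equation}\label{eq:arc}
 |\Psi(w)-\Psi(\xi)|\le C(\im w)^a.
\end{equation}
In the second case this is the Cauchy--Schwarz inequality on a vertical
segment.

\begin{lemma}[Location of the singularities]\label{lem:singular}
The map $\tilde g^{-1}$ is holomorphic in $\HH$ near every point of
$\R\setminus X$.
\end{lemma}

\begin{proof}
It is holomorphic wherever $\Psi(w)\in\Int f(D')$. Suppose that
$w_m\to x\in\R$ and $\Psi(w_m)\notin\Int f(D')$. Along a subsequence,
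$\Psi(w_m)$ tends to a value $v=f(c)$, with $c\in K$ critical, from outside
$f(D)$. Since $f(D)$ is a Jordan disk, some curve in its complement lands at
$v$ and passes through infinitely many $\Psi(w_m)$ and through points of
$R_v$ tending to $v$. By \ref{E:lindelof}, $x\in X$.
\end{proof}

For $\lambda\ge1$, define the truncated Stolz angle
\[
 S_\lambda(x,t)=\{w:\ |w-x|\le\lambda\im w,\ 0<\im w\le t\}.
\]

\begin{lemma}[H\"older landing]\label{lem:landing}
For each $\lambda$, estimate \eqref{eq:arc} holds on $S_\lambda(\xi,1)$ for
all $\xi\in X$, with $C$ and $a$ depending on $\lambda$.
\end{lemma}

\begin{proof}
Let $w\in S_\lambda(\xi,1)$; we may assume that $r=\im w$ is small. A piece
of the arc in \eqref{eq:arc} crosses the half-annulus
$\{u\in\HH:r/4\le|u-\xi|\le r/2\}$ and separates its two real ends. The
harmonic measure of this piece at $w$, in its complement in
$\{0<\im u<2r\}$, is therefore bounded below in terms of $\lambda$. The
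function $\Psi-\Psi(\xi)$ is $O(r^a)$ on the piece and $O(1)$ in the strip.
Apply the two-constants theorem.
\end{proof}

\section{A Schwarz lemma for the inverse map}\label{sec:schwarz}

For an open interval $I$ and $w\in\HH$, let $\pi-\alpha_I(w)$ be the angle
under which $I$ is seen from $w$. The function $\alpha_I$ is harmonic, with
boundary values $0$ on $I$ and $\pi$ off $\overline I$. The \emph{lens}
\[
 L_\vartheta(I)=\{w\in\HH:\alpha_I(w)<\vartheta\}
\]
is bounded by $I$ and a circular arc meeting it at angle $\vartheta$. For
$\vartheta\le\pi/2$ it lies in the half-disk with diameter $I$.

\begin{lemma}[Polynomial factor]\label{lem:factor}
There are a polynomial $F$ and a univalent map $\chi$ of a Jordan domain onto
a neighborhood of $K$ such that $f\circ\chi=F$.
\end{lemma}

\begin{proof}
Take a Jordan domain $V$ with $K\subset V\Subset U$. Let $p$ be a polynomial
whose zeros are those of $(f')^2$ in $\overline V$, with the same
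multiplicities. Write $f=p_1+pf_1$, with $p_1$ a polynomial and $f_1$
holomorphic near $\overline V$. Approximating $f_1$ by Runge's theorem, we
find a polynomial $F$ such that $(F-f)/(f')^2$ is holomorphic and as small as
we wish on $V$. Write $f(z+s)=f(z)+f'(z)s+s^2e(z,s)$, and look for
$\chi(z)=z+f'(z)u(z)$. The equation $f\circ\chi=F$ becomes
\[
 u+u^2e(z,f'u)=(F-f)/(f')^2.
\]
The contraction principle gives a small holomorphic solution $u$. Then $\chi$
is close to the identity on $V$, hence univalent on a slightly smaller Jordan
domain whose image contains $K$.
\end{proof}

\begin{proposition}[One inverse step]\label{prop:step}
There are $\vartheta_0\in(0,\pi/2]$ and $C_1$ with the following property.
For every open interval $I\subset\R\setminus X$, the germ of $\tilde g^{-1}$
along $I$ continues to a univalent map
$\gamma:L_{\vartheta_0}(I)\to\HH$, with $f\circ\Psi\circ\gamma=\Psi$ and
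\begin{equation}\label{eq:schwarz}
 \alpha_{\gamma(I)}(\gamma(w))\le e^{C_1(|I|+|\gamma(I)|)}\alpha_I(w).
\end{equation}
Moreover, on $\R$ the map $g$ is Lipschitz and $\gamma$ is H\"older
continuous.
\end{proposition}

\begin{proof}
Let $K_1=\chi^{-1}(K)$, with external coordinate $\Psi_1$. Near $\R$ we have
$\chi\circ\Psi_1=\Psi\circ\sigma$, where, by reflection, $\sigma$ is the lift
of an analytic circle diffeomorphism. Fix a strip
$\Sigma=\{0<\im w\le t_*\}$ so thin that $\sigma:\Sigma\to\HH$ is defined and
$\Psi(\Sigma)$ contains no critical value of $F$.

By Lemma~\ref{lem:singular}, $\eta=\sigma^{-1}\circ\tilde g^{-1}$ is
holomorphic in $\HH$ along $I$, and there $F\circ\Psi_1\circ\eta=\Psi$. The
polynomial $F$ is a covering over $\Psi(\Sigma)$, and the preimage of this
collar avoids $K_1$ because $F(K_1)=K$. Since $\Sigma$ is simply connected,
$\eta$ continues to a holomorphic map $\Sigma\to\HH$.

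We have $|I|\le1$, so $\alpha_I\ge\pi e^{-C|I|}$ on the top line of $\Sigma$.
The harmonic function $\alpha_{\eta(I)}\circ\eta$ is bounded by $\pi$ and
vanishes on $I$. By the maximum principle,
\[
 \alpha_{\eta(I)}\circ\eta\le e^{C|I|}\alpha_I\qquad\text{on }\Sigma.
\]
For small $\vartheta_0$ it follows that $L_{\vartheta_0}(I)$ and its image
under $\eta$ lie in $\Sigma$. The same inequality holds for $\sigma$ and the
interval $\eta(I)$, whose length is comparable to $|\gamma(I)|$. This gives
\eqref{eq:schwarz} for $\gamma=\sigma\circ\eta$. The relation
$f\circ\Psi\circ\gamma=\Psi$ persists, and it implies univalence because
$\Psi$ is injective on the lens.

The preimage under $F$ of an equipotential of $K$ is compact and disjoint
from $K_1$. Hence $\im\eta\ge1/C$ on the top line of $\Sigma$, and the minimum
principle gives $\im\eta(w)\ge\im w/C$. So $\gamma'\ge1/C$ on
$\R\setminus X$, and $g$ is Lipschitz.

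Finally, let $x\in\R$ be at a small distance $r>0$ from $\xi\in X$. Take
$I=(x-r,x+r)$. By reflection, $\gamma$ is univalent on $B(x,2\kappa r)$ for a
fixed $\kappa>0$. Put $w=x+i\kappa r$ and $z=\Psi(\gamma(w))$. By
Lemma~\ref{lem:landing}, $|f(z)-\Psi(\xi)|\le Cr^a$. As $r\to0$, the point
$z$ approaches $K$, by \eqref{eq:schwarz} and \ref{E:area}. It therefore
tends to $T(\Psi(\xi))$, the only preimage of $\Psi(\xi)$ in $K$, and
$\dist(z,K)\le Cr^{a/d}$. Koebe's theorems and \ref{E:koebe} give
\[
 r\gamma'(x)\le C\im\gamma(w)\le Cr^{a/2d}.
\]
Integrating this bound shows that $\gamma$ is H\"older continuous.
\end{proof}

\section{Return intervals}\label{sec:return}

Let $p_n/q_n$ be the convergents of the rotation number of $g$. We take $n$
large and put $Q=q_{n+1}$. Let $I_n(x)$ be the closed interval with endpoints
$x$ and $g^{q_n}(x)-p_n$. We call an interval \emph{small} if it lies in some
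$I_n(x)$. The maps $g$ and $\gamma$ preserve this property. The
\emph{breakpoints} are the elements of
\[
 \mathcal B=\bigcup_{i=0}^{2Q}g^i(X),
\]
and the \emph{cells} are the components of $\R\setminus\mathcal B$.

For any $x$, the intervals
\begin{equation}\label{eq:partition}
 g^j(I_n(x)),\quad0\le j<Q,\qquad g^j(I_{n+1}(x)),\quad0\le j<q_n,
\end{equation}
cover $\R/\Z$ and have disjoint interiors. Also
$I_{n+1}(x)\subset g^{-q_n}(I_n(x))$ modulo $\Z$. These facts depend only on
the cyclic order of orbits \cite[Chapter I]{dMvS}, so they hold even if $g$
has wandering intervals.

\begin{lemma}[Counting]\label{lem:count}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The intervals \eqref{eq:partition} and the cells are small.
\item There is $A_0$ such that every interval of length at most $e^{-A_0Q}$
is small.
\item If $I$ is open and small, each point of $\R/\Z$ lies in at most three
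of the intervals $\gamma^j(I)$, $0\le j\le2Q$. Hence their total length is at
most $3$, at most $3k$ of them meet $X$, and $I$ contains at most $3k$
breakpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use the inclusion above and take $x\in X$ in \eqref{eq:partition}.
The same inclusion shows that the first $2Q$ iterates of any $I_n(x)$ cover
the circle. As $g$ is Lipschitz, $|I_n(x)|\ge e^{-A_0Q}$ for all $x$, which
gives (b). For (c), note that any $Q$ consecutive iterates of $I$ are
disjoint modulo $\Z$.
\end{proof}

Fix $\vartheta=\frac12e^{-6C_1}\vartheta_0$. Iterating
Proposition~\ref{prop:step} and using the bound on the total length, we
obtain the following.

\begin{lemma}[Iterated lenses]\label{lem:lens}
Let $I$ be open and small, let $j\le2Q$, and suppose that $\gamma^i(I)$
avoids $X$ for $0\le i<j$. Then $\gamma^j$ maps $L_{2\vartheta}(I)$
univalently into $L_{\vartheta_0}(\gamma^j(I))$, and
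$f^j\circ\Psi\circ\gamma^j=\Psi$ there.
\end{lemma}

In this situation $\gamma^j$ extends by reflection to a univalent map on the
disk of radius $2\kappa|I|$ about the midpoint of $I$, where
$\kappa=\kappa(\vartheta)>0$. The image has diameter at most $1$, so
Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
 |(\gamma^j)'|\le C/|I|\qquad
 \text{within distance $\kappa|I|$ of the midpoint of $I$.}
\end{equation}

\begin{lemma}[Exponentially short intervals]\label{lem:short}
For every $A'>0$ there is $A\ge A_0$ such that, for large $n$, every interval
$J$ with $|J|\le e^{-AQ}$ satisfies $|\gamma^j(J)|\le e^{-A'Q}$ for
$0\le j\le2Q$.
\end{lemma}

\begin{proof}
Put $t_0=0$. Given $t_m\le2Q$, let $\ell_m=|\gamma^{t_m}(J)|$, and let $J_m$
be the open interval of length $\sqrt{\ell_m}$ concentric with
$\gamma^{t_m}(J)$. Let $s_m$ be the first time $s\ge t_m$ at which either
$s=2Q$ or $\gamma^{s-t_m}(J_m)$ meets $X$. If $|J_m|\le e^{-A_0Q}$, then
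\eqref{eq:cauchy} gives
\begin{equation}\label{eq:between}
 |\gamma^s(J)|\le C\sqrt{\ell_m}\qquad(t_m\le s\le s_m).
\end{equation}
If $s_m=2Q$, stop. Otherwise put $t_{m+1}=s_m+1$. Since $\gamma$ is H\"older
continuous, $\ell_{m+1}\le C\ell_m^{a/2}$.

For $A$ large, induction gives $\ell_m\le C\exp(-(a/2)^mAQ)$ for all the
indices $m\le3k$ that occur, and the right side of \eqref{eq:between} is at
most $e^{-A'Q}$. The corresponding intervals $g^{t_m}(J_m)$ all contain $J$.
As $g$ is Lipschitz, their union $J^*$ is an interval of length at most
$e^{-A_0Q}$, again for $A$ large. If the construction had not stopped by
$m=3k$, then $\gamma^s(J^*)$ would meet $X$ at the $3k+1$ times
$s_0<\dots<s_{3k}$. This contradicts Lemma~\ref{lem:count}.
\end{proof}

\section{Small scales in the dynamical plane}\label{sec:small}

We first propagate the landing estimate from $X$ to all the breakpoints.

\begin{proposition}[Uniform landing]\label{prop:uniform}
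For all $\lambda\ge1$ and $B>0$ there is $A$ such that, for large $n$,
\[
 \diam\Psi\bigl(S_\lambda(x,e^{-AQ})\bigr)\le e^{-BQ}
 \qquad(x\in\mathcal B).
\]
\end{proposition}

\begin{proof}
Fix $M\ge\max(2,\lambda/\kappa)$. Let $w\in S_\lambda(x,e^{-AQ})$ and
$y=\im w$, and let $J_m$ be the open interval with center $x$ and radius
$M^my$. For $A$ large, $J_{3k+1}$ is small. By Lemma~\ref{lem:count}(c) there
is $m\in\{0,\dots,3k\}$ such that $J_{m+1}\setminus J_m$ contains no
breakpoint. Let $j\ge0$ be the first time at which $\gamma^j(J_{m+1})$
contains a point $\xi\in X$. Then $j\le2Q$, because $x\in\mathcal B$, and the
breakpoint $x'=g^j(\xi)$ lies in $J_m$.

Put $\rho=\lambda M^my$. By Lemma~\ref{lem:lens}, $\gamma^j$ is univalent on
$B(x,2\rho)$ and maps the upper half of this disk into $\HH$. Both $w$ and
$x'$ are within distance $\rho$ of $x$. Koebe's theorems give
\[
 |\gamma^j(w)-\xi|\le C\rho\,|(\gamma^j)'(w)|,\qquad
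 \im\gamma^j(w)\ge\tfrac14y\,|(\gamma^j)'(w)|.
\]
Also $\im\gamma^j(w)\le|\gamma^j(J_{m+1})|$. By Lemma~\ref{lem:short}, it
follows that $\gamma^j(w)\in S_{\lambda'}(\xi,e^{-A'Q})$, where $\lambda'$
does not depend on $A$, and $A'$ is as large as we wish if $A$ is large.
Apply Lemma~\ref{lem:landing} and then $f^j$:
\[
 |\Psi(w)-\Psi(x')|\le C\Lambda^{2Q}e^{-aA'Q}.
\]
So the connected set $\Psi(S_\lambda(x,e^{-AQ}))$ is covered by at most
$k(2Q+1)$ disks of this radius. The claim follows for $A'$ large.
\end{proof}

\begin{lemma}[Critical returns]\label{lem:returns}
There is $C_2>0$ such that $|f^m(c)-c|\ge e^{-C_2m}$ for every critical point
$c\in K$ and every $m\ge1$.
\end{lemma}

\begin{proof}
We first show that $c$ is not periodic. Suppose that it is. Note that
$c\in\partial D$, so $c\in\partial K$. Let $Y\subset\R/\Z$ be the set of $x$
for which $\Psi(x)$ lies in a fixed small disk about $c$. The cycle is
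superattracting, so \ref{E:beurling} shows that $|Y|>0$ and that
$|g^{2Q}(Y)|$ tends to $0$ faster than any exponential in $Q$. Take $A$ from
Lemma~\ref{lem:short} with $A'=1$. Outside the intervals of length $e^{-AQ}$
centered at the breakpoints, \eqref{eq:cauchy} gives
$(\gamma^{2Q})'\le Ce^{AQ}$. Hence
\[
 |Y|\le Ce^{AQ}|g^{2Q}(Y)|+k(2Q+1)e^{-Q}\longrightarrow0,
\]
a contradiction.

Now take $C_2$ large, and suppose that $|f^m(c)-c|<r=e^{-C_2m}$ for some $m$.
On $\overline B(c,2r)$ we have $|(f^m)'|\le2r\Lambda^m\le1/2$, so $f^m$
contracts this disk into itself. The orbit of $c$ then converges to a cycle.
As $c$ is not periodic, $\inf_{m\ge1}|f^m(c)-c|>0$, and the inequality holds
after increasing $C_2$.
\end{proof}

\begin{proposition}[Pullbacks of exponentially small sets]\label{prop:pullback}
There is $B_1$ with the following property for large $N$. Let $z\in K$, and
let $Y_0,\dots,Y_N\subset U$ be connected sets with $T^j(z)\in Y_j$ and
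$f(Y_j)\subset Y_{j-1}$. If $\diam Y_0\le e^{-B_1N}$, then
$\diam Y_j\le e^{-N}$ for all $j\le N$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ such that the closed $\delta$-neighborhood of $K$ lies in
$U$, and such that the critical points in it belong to $K$ and are more than
$2\delta$ apart. By compactness there is $\delta_0\in(0,\delta)$ such that,
for all $z\in K$, the component of $f^{-1}(B(z,\delta_0))$ containing $T(z)$
is relatively compact in $B(T(z),\delta)$. Fix $z$. Put $W_0(r)=B(z,r)$, and
let $W_j(r)$ be the component of $f^{-1}(W_{j-1}(r))$ containing $T^j(z)$.

Let $r_N=\delta_0e^{-B_0N}$. For $B_0$ large, we claim that for all $N\ge0$:
\begin{enumerate}[label=(\roman*)]
\item $W_j(r_N)\subset B(T^j(z),\delta_0)$ for $j<N$;
\item no critical point belongs to two of $W_1(r_N),\dots,W_N(r_N)$.
\end{enumerate}

Suppose that this holds for some $N$. Then the $W_j(r_N)$ are simply
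connected, by the maximum principle, and $f^N:W_N(r_N)\to B(z,r_N)$ is proper
of degree at most $d$. Let $\phi:\D\to W_N(r_N)$ be a Riemann map with
$\phi(0)=T^N(z)$. Then $f^N\circ\phi=z+r_Nb$, where $b$ is a Blaschke product
of degree at most $d$. For $s\le1$, the set $\{|b|<s\}$ is covered by the
disks of radius $2s^{1/d}$ about the zeros of $b$, so its component
containing $0$ lies in $B(0,4ds^{1/d})$. Schwarz's lemma for $\phi$ gives
\begin{equation}\label{eq:blaschke}
 \diam W_N(sr_N)\le8d\delta\,s^{1/d}\qquad(0<s\le1).
\end{equation}

We prove the claim by induction. It is empty for $N=0$. If it holds for all
$j<N$, then \eqref{eq:blaschke} gives, for $B_0$ large,
\[
 \diam W_j(r_N)\le8d\delta\,e^{-B_0(N-j)/d}
 <\min\bigl(\delta_0,e^{-C_2(N-j)}\bigr)\qquad(j<N).
\]
This proves (i). If a critical point $c$ lay in $W_j(r_N)$ and $W_{j'}(r_N)$
with $j<j'\le N$, then $c$ and $f^{j'-j}(c)$ would both lie in $W_j(r_N)$,
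contrary to Lemma~\ref{lem:returns}. This proves (ii).

Finally, $Y_j\subset W_j(2e^{-B_1N})$, and \eqref{eq:blaschke} gives the
proposition for any $B_1>B_0+d$.
\end{proof}

\section{Pinched quasi-invariant curves}\label{sec:curves}

For a cell $I$, let $\beta_I=\{\alpha_I=\vartheta\}$ be the circular arc
bounding $L_\vartheta(I)$. Put $\lambda=1/\sin(\vartheta/2)$. Each point of
$\beta_I$ lies in $S_\lambda(x,1)$, where $x$ is the nearer endpoint of $I$.
By Lemma~\ref{lem:lens} we can define
\[
 \Gamma_{I,j}=\Psi(\gamma^j(\beta_I)),\qquad0\le j\le2Q.
\]

\begin{lemma}[Endpoints]\label{lem:endpoints}
If $I=(x,x')$, then $\Gamma_{I,j}$ joins $T^j(\Psi(x))$ to $T^j(\Psi(x'))$.
\end{lemma}

\begin{proof}
Let $w\to x$ along $\beta_I$. For every subinterval $I'\subset I$ with
endpoint $x$, eventually $w\in L_{2\vartheta}(I')$. So
$\gamma^j(w)\to\gamma^j(x)$ by Lemma~\ref{lem:lens}. Every limit point of
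$\Psi(\gamma^j(w))$ thus lies in $K$ and is mapped by $f^j$ to $\Psi(x)$. The
same applies at $x'$.
\end{proof}

\begin{proposition}[The pullbacks are short on average]\label{prop:mean}
As $n\to\infty$,
\[
 \varepsilon_n:=\max_{I\text{ a cell}}\ \frac1Q\sum_{j=0}^{2Q}
 \diam\Gamma_{I,j}\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Take $A$ from Proposition~\ref{prop:uniform} with $B=2B_1$, and let
\[
 \beta'=\beta_I\cap\{\im w\ge e^{-AQ}\}.
\]
This arc, possibly empty, has hyperbolic length at most $CQ$. The rest of
$\beta_I$ is the union of two arcs, each contained in $S_\lambda(x,e^{-AQ})$
and ending at $x$, for an endpoint $x$ of $I$. Apply
Proposition~\ref{prop:pullback}, with $N=2Q$, to their images under the maps
$\Phi_j=\Psi\circ\gamma^j$, completed by the endpoints of
Lemma~\ref{lem:endpoints}. We get
\begin{equation}\label{eq:tails}
 \diam\Gamma_{I,j}\le2e^{-2Q}+\operatorname{length}\Phi_j(\beta').
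\end{equation}

Let $\mathcal A_j=\int_{L_{2\vartheta}(I)}|\Phi_j'|^2$. For $w\in\beta_I$,
Harnack's inequality for $\alpha_I$ shows that
$B(w,\frac14\im w)\subset L_{2\vartheta}(I)$. By subharmonicity,
\[
 (\im w)^2|\Phi_j'(w)|^2\le C\int_{B(w,\frac14\im w)}|\Phi_j'|^2 .
\]
Since $\beta_I$ is a circular arc, the centers $w$ of those disks that
contain a given point form a set of bounded hyperbolic length. Integrating
against $|dw|/\im w$ therefore gives
$\int_{\beta_I}|\Phi_j'|^2\im w\,|dw|\le C\mathcal A_j$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lengtharea}
 \operatorname{length}\Phi_j(\beta')\le C\sqrt{Q\mathcal A_j}.
\end{equation}

Fix $t>0$. By Lemma~\ref{lem:count}(c), at most $3/t$ indices $j$ have
$|\gamma^j(I)|>t$. For them we use $\diam\Gamma_{I,j}\le C$. For the other
indices, $\gamma^j(L_{2\vartheta}(I))$ lies below height $t$, in the
half-disk over $\gamma^j(I)$. These half-disks cover each point of $\HH/\Z$
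at most three times, so the corresponding $\mathcal A_j$ have sum at most
$3\mathcal E(t)$. Summing \eqref{eq:tails} and \eqref{eq:lengtharea}, and
using the Cauchy--Schwarz inequality again, we obtain
\[
 \varepsilon_n\le\frac C{tQ}+6e^{-2Q}+C\sqrt{\mathcal E(t)},
\]
with $C$ independent of $t$. Let $n\to\infty$, and then $t\to0$.
\end{proof}

\section{Holomorphic averages}\label{sec:averages}

Define
\[
 E_n=\Psi(\mathcal B),\qquad
 \Omega_n=(K\setminus E_n)\cup\bigcup_{I\text{ a cell}}\Psi(L_\vartheta(I)).
\]
The set $E_n$ is finite. For $j<Q$, extend $T^j$ by
$T^j(\Psi(w))=\Psi(\gamma^j(w))$ for $w\in L_\vartheta(I)\cup\beta_I$.

\begin{lemma}[The enclosed domain]\label{lem:domain}
The set $\Omega_n$ is open, and
$\partial\Omega_n\subset E_n\cup\bigcup_I\Gamma_{I,0}$. The maps $T^j$,
$j<Q$, are holomorphic on $\Omega_n$ and take values in a disk independent
of $n$.
\end{lemma}

\begin{proof}
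A point of $\{0<\im w\le1\}$ that lies in no lens $L_\vartheta(I)$ belongs to
$S_\lambda(x,1)$ for some breakpoint $x$. The images of these Stolz angles
accumulate on $K$ only at $E_n$. This proves the first sentence. Boundedness
follows from Lemma~\ref{lem:lens}, and holomorphy is clear off $K$.

Let $z\in K\setminus E_n$. For $i<Q$, the point $T^i(z)$ is not the image of
a critical point in $K$, so it lies in $\Int f(D')$. Hence $\tilde f^{-j}$ is
holomorphic on a disk $O\subset\Omega_n$ about $z$, and it equals $T^j$ on
$O\cap K$. Let $W$ be a component of $O\setminus K$. Follow the segment from
a point of $W$ towards $z$ until it first meets $K$. The meeting point is not
in $E_n$. By \ref{E:lindelof}, this segment lifts to a curve in some
$L_\vartheta(I)$ that lands at a point of the open interval $I$. Near that
point $\gamma^j=\tilde g^{-j}$. So $T^j=\tilde f^{-j}$ on an open subset of
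$W$, hence on $W$. Thus $T^j=\tilde f^{-j}$ on $O$.
\end{proof}

\begin{proposition}[Uniform polynomial averages]\label{prop:averages}
For every polynomial $P$,
\[
 \norm{A_QP-P(0)}_K\le C_P\,\varepsilon_n\longrightarrow0.
\]
\end{proposition}

\begin{proof}
Let $L_P$ be a Lipschitz constant of $P$ on the disk of
Lemma~\ref{lem:domain}. Two breakpoints $x,x'$ that lie in one small interval
are separated by at most $3k+1$ cells. By Lemma~\ref{lem:endpoints},
\begin{equation}\label{eq:neighbors}
 \frac1Q\sum_{j=0}^{2Q}|T^j(\Psi(x))-T^j(\Psi(x'))|\le(3k+1)\varepsilon_n.
\end{equation}
Fix $\xi\in X$, and put $z_i=\Psi(g^i(\xi))$ for $i\in\Z$, so that
$T(z_i)=z_{i-1}$. We have
\[
 A_QP(z_i)-A_QP(z_{i-1})=\frac{P(z_i)-P(z_{i-Q})}Q.
\]
Apply \eqref{eq:neighbors} to the endpoints of $I_{n+1}(g^Q(\xi))$, which
correspond to $z_Q$ and $z_{2Q}$. With $b=A_QP(z_0)$, this gives
\[
 \max_{0\le i\le2Q}|A_QP(z_i)-b|
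 \le\frac{L_P}Q\sum_{i=1}^{2Q}|z_i-z_{i-Q}|\le(3k+1)L_P\varepsilon_n.
\]
By \eqref{eq:partition}, every breakpoint shares a small interval, modulo
$\Z$, with some $g^i(\xi)$, $0\le i\le2Q$. So \eqref{eq:neighbors} gives
$|A_QP-b|\le(6k+2)L_P\varepsilon_n$ on $E_n$. On each arc $\Gamma_{I,0}$, the
function $A_QP$ differs from its value at an endpoint by at most
$L_P\varepsilon_n$. Hence $|A_QP-b|\le(6k+3)L_P\varepsilon_n$ on these arcs,
and Proposition~\ref{prop:criterion} applies to $\Omega_n$ and $E_n$.
\end{proof}

\section{Unique ergodicity}\label{sec:ergodicity}

Where \cite{PM26} uses Mergelyan's theorem, we use harmonic approximation. It
requires no information on the interior of $K$.

\begin{known}[Walsh--Lebesgue, see {\cite[Chapter II]{Gam}}]\label{input:walsh}
If $K\subset\C$ is compact and full, the real parts of polynomials are
uniformly dense in the continuous real functions on $\partial K$.
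\end{known}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Integrating Proposition~\ref{prop:averages} against $\mu\in\Mf(K)$ gives
\begin{equation}\label{eq:moments}
 \int P\,d\mu=P(0)\qquad\text{for every polynomial }P.
\end{equation}
The homeomorphism $\tilde f$ preserves $\partial K$ and $\Int K$. So
$\partial K$ carries an invariant probability measure $\omega$. By
Theorem~\ref{input:walsh}, at most one probability measure on $\partial K$
satisfies \eqref{eq:moments}. Thus $\omega$ is unique. It equals $\delta_0$
in case (a) and the harmonic measure of $\Delta$ at $0$ in case (b), since
these measures satisfy \eqref{eq:moments}.

Let $\mu\ne\omega$ be ergodic. It gives positive mass to a component $W$ of
$\Int K$, which is simply connected because $K$ is full. By Poincar\'e
recurrence, some $f^p$ is an automorphism of $W$ with a recurrent point. Such
an automorphism has a fixed point $z_*\in W$. Apply \eqref{eq:moments} to the
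invariant measure on the cycle of $z_*$. If $z_*\ne0$, a polynomial vanishing
on this cycle and not at $0$ gives a contradiction. So $z_*=0$, we are in
case (b), and $W=\Delta$.

In case (b), $f|_\Delta$ is an automorphism fixing $0$. A Riemann map
conjugates it to the rotation by $\theta$; in particular $f$ is linearizable.
The ergodic measures of this rotation are the ones listed.
\end{proof}

Corollary~\ref{cor:birkhoff} is the usual reformulation of unique ergodicity.

\section{Quadratic polynomials}\label{sec:quadratic}

Write $f_\theta(z)=(z-c_\theta)^2+v_\theta$. An irrational number is
\emph{eventually golden} if all but finitely many entries of its continued
fraction equal $1$. For such $\theta$, the Siegel disk $Z_\theta$ is a
quasidisk with $c_\theta$ on its boundary.

\begin{known}[Dudko--Lyubich \cite{DL}; see also {\cite[Sections 1 and 2.1]{DLim}}]\label{input:DL}
For eventually golden $\theta$, the set $\overline{Z_\theta}$ lies in a closed
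quasidisk $\widehat Z_\theta$, the \emph{pseudo-Siegel disk}, whose
dilatation is bounded by a universal constant. Every irrational $\theta$ is a
limit of eventually golden $\theta_j$ such that, in the Hausdorff topology,
$\widehat Z_{\theta_j}$ converges to a closed quasidisk and
$\overline{Z_{\theta_j}}$ converges to the \emph{Mother Hedgehog} $H_\theta$.
This is a full continuum that contains $0$ and $c_\theta$ and is mapped
homeomorphically onto itself by $f_\theta$.
\end{known}

We also need one feature of the construction, as described in
\cite[Section 2.1]{DLim}:
\begin{equation}\label{eq:value}
 v_\theta\in\partial\widehat Z_\theta\qquad
 \text{for eventually golden }\theta.
\end{equation}
To see this, give $\partial Z_\theta$ its invariant length, let $q_m$ be the
denominators of $\theta$, and put $l_m=\dist(q_m\theta,\Z)$. The disk
$\widehat Z_\theta$ is obtained by filling in fjords over finitely many arcs
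of $\partial Z_\theta$. An arc of level $m$ stays at distance at least
$\mathbf M'l_{m+1}$ from the critical points of $f_\theta^{q_{m+1}}$, where
$\mathbf M'$ is a large constant. The preimage of $v_\theta$ in
$\partial Z_\theta$ under $f_\theta^{q_{m+1}}$ is such a critical point, and
its distance to $v_\theta$ is $l_{m+1}$. So none of the arcs contains
$v_\theta$.

\begin{proposition}\label{prop:mother}
For every irrational $\theta$, $H_\theta$ is a non-flat Siegel compactum of
$f_\theta$.
\end{proposition}

\begin{proof}
By \eqref{eq:value}, there are uniformly quasiconformal homeomorphisms
$\phi_j$ of $\C$ with $\phi_j(\overline\D)=\widehat Z_{\theta_j}$ and
$\phi_j(1)=v_{\theta_j}$. The function
\[
 \tau_j=c_{\theta_j}+\sqrt{\phi_j-v_{\theta_j}}
\]
has two continuous branches on $\overline\D$. Choose the one whose image
contains $\overline{Z_{\theta_j}}$. Along a subsequence, $\phi_j$ converges to
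a quasiconformal homeomorphism $\phi$, and $\tau_j$ converges uniformly to a
branch $\tau$ of $c_\theta+\sqrt{\phi-v_\theta}$. Since
$f_\theta\circ\tau=\phi$, the set $D=\tau(\overline\D)$ is a closed Jordan
disk, which $f_\theta$ maps bijectively onto the quasidisk
$\phi(\overline\D)$. It contains $H_\theta$. By the remark after
Definition~\ref{def:nonflat}, condition \eqref{eq:nonflat} holds.

It remains to prove that $g$ has irrational rotation number.
Section~\ref{sec:external} did not use this property. Suppose that the
rotation number is $p/q$. No point of $X$ is periodic modulo $\Z$, since
$c_\theta$ is not periodic. By Lemma~\ref{lem:singular} and reflection,
$g^q-p$ is analytic near each of its fixed points, and there $\Psi$
conjugates it to $f_\theta^q$. In particular it is not locally the identity,
and its fixed points are isolated. Between two consecutive ones, all orbits
converge to one endpoint. That endpoint is attracting or parabolic, so it
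attracts a nonempty open subset of $\HH$. We obtain an open set of points
whose $f_\theta$-orbits are bounded and never enter $H_\theta$.

On the other hand, every bounded Fatou component of $f_\theta$ eventually
maps to a Siegel disk centered at $0$, and the boundary of that disk lies in
the postcritical set \cite{Mil}. Since $H_\theta$ is full, it contains the
Siegel disk. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic} and Corollary~\ref{cor:physical}]
The critical point lies on $\partial H_\theta$, so the postcritical set is a
compact invariant subset of $\partial H_\theta$. When the Siegel disk exists,
it is the component of $\Int H_\theta$ containing $0$, because
$\Int H_\theta$ lies in the Fatou set. The theorem now follows from
Proposition~\ref{prop:mother} and Theorem~\ref{thm:main}.

By a theorem of Lyubich, the orbit of almost every point of the Julia set of
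a polynomial converges to the postcritical set; see
\cite[Theorem 3.9]{McM}. Every limit of the empirical measures of such an
orbit is invariant and carried by that set, so it equals $\omega_\theta$.
\end{proof}

\section{Further questions}\label{sec:further}

\textbf{Flat critical values.}
\medskip

One would like Theorem~\ref{thm:main} to hold for every Siegel compactum. We
have neither a proof nor a counterexample, and we know no Siegel compactum
for which \eqref{eq:nonflat} fails. The H\"older rate is what the present
method needs: the estimate \eqref{eq:lengtharea} can afford a hyperbolic
length $O(Q)$, while Proposition~\ref{prop:pullback} starts from a Euclidean
size that is exponentially small in $Q$.

\bigskip
\textbf{Higher degree.}
\medskip

Dudko, Luo and Zhang \cite{DLZ} have constructed pseudo-Siegel disks and
Mother Hedgehogs for multicritical polynomials of Zakeri type.
Theorem~\ref{thm:main} puts no restriction on the number of critical points,
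their degrees, or the relative position of their orbits. We expect it to
apply to these hedgehogs, but we have not verified its hypotheses for them.

\end{document}
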